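\documentclass[11pt]{amsart}
\usepackage{amssymb}

\def\Q{{\mathbf Q}}
\def\Qb{\overline{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\C{{\mathbf C}}
\def\R{{\mathbf R}}
\def\F{{\mathbf F}}
\def\P{{\mathbf P}}
\def\A{{\mathcal A}}
\def\E{{\mathcal E}}
\def\G{{\mathcal G}}
\def\O{{\mathcal O}}
\def\Y{{\mathcal Y}}
\def\y{{\mathbf y}}
\def\Gal{\mathrm{Gal}}
\def\End{\mathrm{End}}
\def\Hom{\mathrm{Hom}}
\def\Lie{\mathrm{Lie}}
\def\Mat{\mathrm{Mat}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\PSL{\mathrm{PSL}}
\def\Gr{\mathrm{Gr}}
\def\tr{\mathrm{tr}}
\def\hgt{\mathrm{ht}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\title[Pencils of cyclic covers and endomorphism rings]
{Finiteness of jacobians with extra endomorphisms in pencils of cyclic
covers of the projective line}
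\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime, $h(x)$ a Morse polynomial of degree $n\ge 5$ with
algebraic coefficients, and $J_t$ the jacobian of the curve $y^p=h(x)-t$.
We prove that $\End(J_t)\cong\Z[\zeta_p]$ for all but finitely many
\emph{complex} numbers $t$, unless $(p,n)$ is $(3,5)$, $(3,6)$ or $(5,5)$;
in those three cases the exceptions are dense. This is a case of the
Zilber--Pink conjecture for families of abelian varieties that nowhere
degenerate. It follows from a theorem on complete curves through a CM point
in unitary Shimura varieties: the height of a fibre with extra
endomorphisms is polynomially bounded in terms of its degree.
\end{abstract}

\maketitle

\section{Introduction}

We view the field $\Qb$ of algebraic numbers as a subfield of $\C$ and write
$\hgt$ for the absolute logarithmic height. Let $p$ be an odd prime and
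$\zeta_p$ a primitive $p$th root of unity. Let $h(x)\in\Qb[x]$ be a
{\sl Morse polynomial} of degree $n$, that is, one with $n-1$ distinct
critical values. If $t\in\C$ is not a critical value, we write $J_t$ for the
jacobian of the smooth projective model of
$$y^p=h(x)-t.$$
The automorphism $(x,y)\mapsto(x,\zeta_py)$ makes $\Z[\zeta_p]$ a subring of
$\End(J_t)$. We call $t$ {\sl exceptional} if $\End(J_t)\ne\Z[\zeta_p]$.

Zarhin \cite{Zarhin} proved that, for $n\ge5$, the number $t$ is not
exceptional if the Galois group of $h(x)-t$ over some field of definition is
symmetric or alternating. This covers all transcendental $t$ and, by
Hilbert's irreducibility theorem, most $t$ in a given number field. It says
nothing about the infinitely many algebraic $t$ with a smaller Galois group.
We show that the Galois condition may be dropped at the cost of a finite set.

\begin{thm}
\label{main}
Let $p$ be an odd prime and $h(x)\in\Qb[x]$ a Morse polynomial of degree
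$n\ge5$.
\begin{enumerate}
\item[(i)] If $(p,n)\notin\{(3,5),(3,6),(5,5)\}$ then only finitely many
$t\in\C$ are exceptional. In particular, $J_t$ is simple for all but
finitely many $t\in\C$.
\item[(ii)] In the three remaining cases the exceptional $t$ are dense in
$\C$.
\item[(iii)] In all cases there is a constant $c=c(p,h)$ such that
$\hgt(t)\le c\,[\Q(t):\Q]^c$ for every exceptional $t\in\Qb$.
\end{enumerate}
\end{thm}

We deduce this from a statement about abelian schemes. Let $F$ be a CM-field
with ring of integers $\O$. Let $S$ be a smooth connected {\sl projective}
curve over $\Qb$, and $\A\to S$ a polarized abelian scheme with an action of
$\O$ that is stable under the Rosati involution. For each embedding
$\iota:F\to\C$, the $\iota$-eigenspaces in $H_1(\A_s,\C)$ form a local system
$H_\iota$ of rank $d=2\dim(\A_s)/[F:\Q]$. We write $a_\iota$ for the
multiplicity of $\iota$ in $\Lie(\A_s)$ and put $b_\iota=d-a_\iota$. A point
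$s\in S(\C)$ is {\sl exceptional} if the ring $\End_\O(\A_s)$ of $\O$-linear
endomorphisms is larger than $\O$.

\begin{thm}
\label{general}
Suppose that $d\ge3$ and that the following conditions hold.
\begin{enumerate}
\item[(a)] There is an embedding $\iota_0$ with $a_{\iota_0},b_{\iota_0}>0$
such that the Zariski closure of the monodromy group of $H_{\iota_0}$
contains $\SL_d$.
\item[(b)] There is a point $s_0\in S(\Qb)$ such that
$\End(\A_{s_0})\otimes\Q$ contains a commutative semisimple $F$-algebra $E$
of dimension $d$ over $F$.
\end{enumerate}
Fix a Weil height $\hgt_S$ on $S$ and a number field $k$ over which $S$ is
defined. Then there is a constant $c$ such that every exceptional
$s\in S(\Qb)$ satisfies
$$\hgt_S(s)\le c\,[k(s):k]^c.$$
If moreover $a_{\iota_0},b_{\iota_0}\ge2$ then $S(\C)$ contains only finitely
many exceptional points.
\end{thm}

\begin{rem}
Finiteness of the exceptional points of {\sl bounded degree} follows from a
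theorem of Cadoret and Tamagawa \cite{CT}. Finiteness without a bound on the
degree is predicted by the Zilber--Pink conjecture, and the main obstacle is
the height bound; see the survey \cite{Daw}. Andr\'e
\cite[Ch.~X]{Andre} obtained such bounds by means of $G$-functions centered
at a degenerate fibre. His method was developed by Daw and Orr, Papas, and
Urbanik. It does not apply in this form to $J_t$, which has potentially good
reduction at every point of the $t$-line.

If the center is a smooth fibre, the primes at which that fibre is
supersingular cause difficulties, and the bounds of \cite{DOP,PapasG} depend
on these primes. Unconditional results were recently obtained for curves in
$Y(1)^3$ by Papas \cite{PapasY} and for curves in $\mathcal A_2$ in
\cite{OpenAI}. Theorem \ref{general} applies in arbitrarily large dimension.
It is not the full conjecture for curves in unitary Shimura varieties: we
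need a CM fibre, and we treat only the special subvarieties that are defined
by endomorphisms.
\end{rem}

\begin{ex}
The polynomial $x^n-x$ is Morse. Hence for every odd prime $p$ and every
$n\ge7$, the jacobian of $y^p=x^n-x-t$ has endomorphism ring $\Z[\zeta_p]$
for all but finitely many $t\in\C$.
\end{ex}

\begin{rem}
We use torsion points in place of periods. An extra endomorphism lifts $s$,
with a bounded extension of its field of definition, to a cover of $S$ of
arbitrarily large level $\ell$. The height of $s$ is the sum, over all places,
of its proximities to $s_0$. By Weil's decomposition theorem, in the form
studied by Sprind\v zuk and Bombieri \cite{Bombieri}, this sum should be
spread evenly over the sheets of the cover. We show that complex
multiplication confines it to a small proportion of them. At supersingular
primes no single sheet is excluded. There we use a conjugate $s'$ of $s$ under
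the decomposition group, and it is the {\sl pair} of sheets through $s$ and
$s'$ that is confined. Using two different levels in succession then bounds
the height. Finiteness follows by the method of Pila and Zannier \cite{PZ}.
\end{rem}

Sections \ref{cm} and \ref{mat} contain auxiliary results on CM abelian
varieties and on matrices over finite fields. Sections \ref{endo} and
\ref{covers} collect the estimates that we need. Theorem \ref{general} is
proved in Sections \ref{height} and \ref{finite}, and Theorem \ref{main} in
Section \ref{jac}.

\section{Abelian varieties of CM-type}
\label{cm}

Until the end of Section \ref{finite} we keep the assumptions of Theorem
\ref{general} and put $A_0=\A_{s_0}$. We may replace $S$ by a finite cover and
enlarge $k$. So we assume that $k$ is Galois over $\Q$, that it contains the
images of all homomorphisms $E\to\Qb$, and that $\A$, its polarization, the
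action of $\O$, the point $s_0$ and all endomorphisms of $A_0$ are defined over
$k$. By Gabber's lemma \cite{Deligne} we may also assume that $\A$ extends to
a semi-abelian scheme over a proper model of $S$ over the integers of $k$.

We write $\Gal(K)$ for $\Gal(\Qb/K)$. For a finite place $v$ of $\Qb$, we write
$I_v\subset G_v\subset\Gal(\Q)$ for its inertia and decomposition groups.

Let $X=\Hom(E,\Qb)$. For $\xi\in X$ let $\epsilon(\xi)\in\{0,1\}$ be the
multiplicity of $\xi$ in $\Lie(A_0)$. We call $\sigma\in\Gal(\Q)$
{\sl neutral} if
$$\epsilon(\sigma\xi)-\epsilon(\sigma\xi')=\epsilon(\xi)-\epsilon(\xi')
\quad\text{whenever }\xi|_F=\xi'|_F.$$
The neutral elements form a subgroup that contains $\Gal(k)$.

Let $\ell$ be a sufficiently large prime that splits completely in $k$, and
let $\mathfrak l$ be a prime of $\O$ above $\ell$. The $\F_\ell$-space
$V_0=A_0[\mathfrak l]$ is a sum of $d$ lines, on which $E\cap\End(A_0)$ acts by
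distinct characters. We fix a basis $e_1,\dots,e_d$ of $V_0$ taken from these
lines. Then $\Gal(k)$ acts on $V_0$ by diagonal matrices $\rho(\gamma)$.

\begin{lem}
\label{cmlemma}
\begin{enumerate}
\item[(i)] Let $v\nmid\ell$ be a finite place of good reduction for $A_0$ such
that all elements of $G_v$ are neutral. Then every $\O$-linear endomorphism
of the geometric reduction of $A_0$ acts on $V_0$ by a matrix that has a zero
off-diagonal entry.
\item[(ii)] Suppose that $\tau\in\Gal(\Q)$ is not neutral, and let
$k_1\supset k$ be a number field with $2[k_1:\Q]<\ell-1$. Then there is
$\gamma\in\Gal(k_1)$ such that $\rho(\gamma)^{-1}\rho(\tau^{-1}\gamma\tau)$ is
not scalar.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The Frobenius endomorphism of the reduction over $\F_q$ is an element
$\pi$ of $E$. The Shimura--Taniyama formula \cite[Lemme 5]{Tate} says that
$v(\xi(\pi))/v(q)$ is the average of $\epsilon(\sigma\xi)$ over
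$\sigma\in G_v$. Since $a_{\iota_0},b_{\iota_0}>0$, there are $\xi,\xi'$
extending $\iota_0$ with $\epsilon(\xi)=1$ and $\epsilon(\xi')=0$. By
neutrality the two averages differ by $1$. So $\xi(\pi)/\xi'(\pi)$ is not a
root of unity, and neither is any of its conjugates. Hence $\pi$ has two
eigenvalues on the $\mathfrak l$-adic Tate module whose ratio is not a root of
unity. Every endomorphism of the reduction commutes with a power of $\pi$, so
its corresponding matrix entry vanishes.

(ii) Let $v$ be a place above $\ell$. Reduction modulo $v$ identifies the lines
$\F_\ell e_i$ with the $\xi\in X$ that extend a certain embedding $\iota$ of
$F$, and every $\iota$ arises from some $v$. The corresponding summand of the
$\ell$-divisible group of $A_0$ has height $1$ and dimension $\epsilon(\xi)$.
So $I_v$ acts on the line attached to $\xi$ by $\omega^{\epsilon(\xi)}$, where
$\omega$ is the cyclotomic character modulo $\ell$. At the place $\tau^{-1}v$
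the same line is attached to $\tau^{-1}\xi$. Therefore, for $\gamma\in I_v$,
the matrix $\rho(\gamma)^{-1}\rho(\tau^{-1}\gamma\tau)$ has the diagonal
entries
$$\omega(\gamma)^{\epsilon(\tau^{-1}\xi)-\epsilon(\xi)},\qquad \xi|_F=\iota.$$
Since $\tau^{-1}$ is not neutral, we can choose $v$ so that two of these
exponents differ, necessarily by $1$ or $2$. The group
$\omega(I_v\cap\Gal(k_1))$ has order at least $(\ell-1)/[k_1:\Q]>2$, and the
assertion follows.
\end{proof}

\section{Matrices over finite fields}
\label{mat}

In this section $d\ge3$, the prime $\ell$ is larger than $d$, and
$\G=\SL_d(\F_\ell)$ acts on $\Mat_d(\F_\ell)$ by conjugation. We call a matrix
$g$ {\sl nondegenerate} if $g-a$ has rank at least $2$ for every
$a\in\overline{\F}_\ell$.

\begin{lem}
\label{cycle}
A nondegenerate matrix is conjugate over $\overline{\F}_\ell$ to a matrix
$(x_{ij})$ with $x_{21}=0$ and $x_{12}x_{23}x_{31}\ne0$.
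\end{lem}

\begin{proof}
Adding a scalar, we may assume that $g$ is invertible. Suppose first that some
vectors $f_1$, $f_3=gf_1$, $f_2=g^2f_1$ are linearly independent. Then $gf_2$
is not in the span of $f_2$ and $f_3$. So we can complete $f_1,f_2,f_3$ to a
basis in which $x_{12}\ne0$. In this basis $x_{21}=0$ and $x_{31}=x_{23}=1$.

Otherwise $g^2=\alpha g+\beta$ with $\beta\ne0$. By nondegeneracy the rational
canonical form of $g$ has at least two blocks of size $2$. So there are
$f_1,f_3$ such that $f_1,gf_1,f_3,gf_3$ are independent. In a basis that begins
with $f_1$, $f_2=g(f_1+f_3)$, $f_3$, $f_4=gf_1-f_3$, we have $x_{21}=0$,
$x_{31}=x_{23}=1$ and $x_{12}=\beta$.
\end{proof}

\begin{lem}
\label{sparse}
There is a constant $c=c(d)$ such that the following holds for every
nondegenerate $g\in\Mat_d(\F_\ell)$.
\begin{enumerate}
\item[(i)] Let $N\subset\F_\ell$. In the $\G$-orbit of $g$, the proportion of
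matrices that have a zero off-diagonal entry, or whose $(1,1)$-entry lies in
$N$, is at most $c(1+\#N)/\ell$.
\item[(ii)] Let $\Delta\subset\G\times\G$ be a subgroup that maps onto both
factors. Suppose that $\Delta$ is normalized by a pair $(r,r')$ of invertible
diagonal matrices such that $r^{-1}r'$ is not scalar. Let
$g'\in\Mat_d(\F_\ell)$. In the $\Delta$-orbit of $(g,g')$, the proportion of
pairs whose members are conjugate by a diagonal matrix is at most $c/\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
A polynomial of bounded degree that is not identically zero on the algebraic
group $\SL_d$ vanishes on a proportion $O(1/\ell)$ of $\G$. Write $x^0$ for the
traceless part of a matrix $x$. The adjoint representation of $\SL_d$ is
absolutely irreducible. So its matrix coefficient
$\gamma\mapsto\tr(x^0\gamma g^0\gamma^{-1})$ determines the tensor
$x^0\otimes g^0$, and is not constant unless this tensor is zero. This gives
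(i).

In (ii), the members of a pair to be counted have the same diagonal. By
Goursat's lemma, the image of $\Delta$ in $\PSL_d(\F_\ell)^2$ is the whole group
or the graph of an automorphism. In the first case (i) applies. In the second
case there is $C\in\GL_d(\F_\ell)$ such that the automorphism is
$\gamma\mapsto C\gamma C^{-1}$ or
$\gamma\mapsto C\,{}^t\gamma^{-1}C^{-1}$. The orbit then consists of the pairs
$$\bigl(\gamma g\gamma^{-1},\ C(\gamma g_1\gamma^{-1})^*C^{-1}\bigr),
\qquad\gamma\in\G,$$
where $g_1$ is a fixed matrix and $*$ is the identity or the transposition,
respectively. It suffices to find a polynomial equation of bounded degree in
$\gamma$ that holds for the pairs to be counted but not identically.

Let $P_i$ be the $i$th diagonal matrix unit and $P_i'=(C^{-1}P_iC)^*$. Equality
of the diagonals means that
$$\tr(P_i\gamma g\gamma^{-1})=\tr(P'_i\gamma g_1\gamma^{-1})
\qquad(1\le i\le d).$$
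Assume that these equations hold identically. Their sum gives
$\tr(g)=\tr(g_1)$, and then $P_i^0\otimes g^0=(P_i')^0\otimes g_1^0$. The
proportional matrices $P_i^0$ and $(P'_i)^0$ both have the eigenvalue $-1/d$
with multiplicity $d-1\ge2$, so they are equal. Hence $g_1=g$ and $C$ is
diagonal.

If $*$ is the identity then $r^{-1}r'$ is scalar, because $(r,r')$ normalizes
the graph. This is excluded, so $*$ is the transposition. The function
$x_{12}x_{23}x_{31}$ is invariant under diagonal conjugation. Therefore the
pairs to be counted satisfy
$$x_{12}x_{23}x_{31}=x_{21}x_{32}x_{13},\qquad x=\gamma g\gamma^{-1}.$$
By Lemma \ref{cycle} this equation does not hold identically.
\end{proof}

\section{Endomorphisms and heights}
\label{endo}

Fix a function $u\in k(S)$ with a simple zero at $s_0$. Let $s\in S(\Qb)$ be an
exceptional point with $u(s)\ne0,\infty$, and put
$$H=\hgt(u(s)),\qquad D=[k(s):k],\qquad Q=2+D+\log(1+H).$$
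From now on $c$ stands for positive constants that do not depend on $s$; its
value may change from one occurrence to the next. We call a quantity
{\sl small} if it is at most $Q^c$. Our aim is to prove that
\begin{equation}
\label{goal}
H\ \text{is small.}
\end{equation}
This implies $H\le cD^c$, which is the first assertion of Theorem
\ref{general}.

For a homomorphism $\phi$ of polarized abelian varieties, let $\|\phi\|$ be its
operator norm for the metrics given by the polarizations. Its square is the
largest eigenvalue of $\phi^\dagger\phi$, where $\dagger$ is the Rosati adjoint.
So it does not change under Galois conjugation.

We use the following theorem of Masser and W\"ustholz \cite{MW}. Let $A$ be a
polarized abelian variety over a number field, with fixed dimension and degree
of polarization. Then the discriminant of $\End(A)$ for the Rosati form is
bounded by a polynomial in the degree of the field and the Faltings height of
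$A$. By Minkowski's second theorem, $\End(A)\otimes\Q$ is spanned by
endomorphisms whose norms satisfy a bound of the same kind. The Faltings height
of $\A_s$ is at most $c(H+1)$.

\begin{lem}
\label{norms}
There is $\phi\in\End_\O(\A_s)\setminus\O$ with $\phi^\dagger=\phi$ and
$\|\phi\|\le(D(H+2))^c$. If $B$ is a fixed polarized abelian variety over $\Qb$
with an action of $\O$, and $\Hom_\O(B,\A_s)\ne0$, then this group has a nonzero
element of norm at most $(D(H+2))^c$.
\end{lem}

\begin{proof}
The projection of $\Hom(B,\A_s)\otimes\Q$ or $\End(\A_s)\otimes\Q$ onto the
subspace of $F$-linear elements is given by a fixed idempotent of
$F\otimes_\Q F$. Applying the theorem just quoted to $B\times\A_s$, we get the
second assertion. In the same way we get $\phi_1\in\End_\O(\A_s)\setminus\O$ of
norm at most $(D(H+2))^c$. Fix a nonzero $\theta\in\O$ with
$\bar\theta=-\theta$. At least one of $\phi_1+\phi_1^\dagger$ and
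$\theta(\phi_1-\phi_1^\dagger)$ is not in $\O$, and we take it as $\phi$.
\end{proof}

We fix such a $\phi$. It is semisimple. Lemma \ref{sparse} will not apply if
$\phi$ differs from a scalar by an operator of rank one, so we treat that case
first.

\begin{prop}
\label{rankone}
Suppose that the characteristic polynomial of $\phi$ on the $F$-space
$H_1(\A_s,\Q)$ has a root of multiplicity $d-1$. Then $H\le cQ$.
\end{prop}

\begin{proof}
Since $d\ge3$, this root $a$ lies in $F$. The image of a multiple of $\phi-a$ is
an abelian variety with complex multiplication by $\O$. It is $\O$-isogenous to
a member $B$ of a fixed finite list. Lemma \ref{norms} gives a nonzero
$\O$-linear $\psi:B\to\A_s$ with $\log\|\psi\|\le cQ$, and $\psi$ has finite
kernel. The CM-type of $B$ contains $\iota_0$ or its complex conjugate; call
this embedding $\iota$. Let $\E$ be the dual of the $\iota$-part of
$\Lie(\A/S)$, and $L$ the dual of the $\iota$-part of $\Lie(B)$. Then
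$\psi^*:\E_s\to L$ is a surjection onto a line, and so defines a point $x$ of
$\P(\E)$ above $s$.

By Griffiths' curvature formula \cite{Griffiths}, every quotient bundle of $\E$
has degree $\ge0$, and a quotient of degree $0$ splits off as a subbundle that
is horizontal for the Gauss--Manin connection. But $H_\iota$ is irreducible and
$\E$ has rank less than $d$. So all nonzero quotients have positive degree, and
$\E$ is ample \cite{Hartshorne}. Hence the height of $x$ for the tautological
line bundle is at least $H/c-c$.

This height is, up to a constant, the arithmetic degree of $L$ for the quotient
norms. We take the norms on $\E$ from the polarization at the infinite places
and from the semi-abelian model at the finite places. The line $L$ also has
fixed norms, defined in the same way by $B$. For these, $\psi^*$ has norm at
most $\|\psi\|$ at the infinite places. It has norm at most $1$ at the finite
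places, because $\psi$ extends to the semi-abelian models. So the height of $x$
is at most $c+\log\|\psi\|\le cQ$.
\end{proof}

In Sections \ref{covers} and \ref{height} we may therefore assume that all roots
of the characteristic polynomial of $\phi$ over $F$ have multiplicity at most
$d-2$.

\section{Torsion covers}
\label{covers}

Let $\Omega$ be the set of places of $\Qb$. For a function on $\Omega$ that
comes from the places of a number field $L$, we write $\int$ for the sum of its
values with the weights $[L_v:\Q_v]/[L:\Q]$. A {\sl small family} is such a
function $v\mapsto B_v\ge1$, equal to $1$ above almost all primes, for which
$\int\log B_v$ is small. A polynomial over $\Qb$ is {\sl small} if its degree,
the affine height of its coefficient vector, and the degree of the field
generated by its coefficients are all small. We use the following facts about
polynomials in at most four variables.

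\begin{enumerate}
\item[(F1)] Resultants and suitably normalized factors of small polynomials are
small \cite[\S1.6]{BG}. An isolated common zero of four small polynomials has
small height, by the arithmetic B\'ezout theorem \cite[\S2.2]{KPS}.
\item[(F2)] Let $\Phi(U,W)$ be small and separable in $W$. Then there is a small
family $(B_v)$ with the following property. All Puiseux roots $W=W(U)$ of $\Phi$
converge for $0<|U|_v<1/B_v$, and those of order $\ge0$ are bounded there by
$B_v$. This is the quantitative Eisenstein theorem \cite[Theorem 6.3]{BB}.
\end{enumerate}

For each $v$ the function $u$ identifies a $v$-adic neighbourhood $\mathbf D_v$
of $s_0$ with an open disc. Its radius depends only on the place of $\Q$ below
$v$, and above almost all primes $\mathbf D_v$ is the residue disc, of radius
$1$. Put $\lambda_v=-\log|u(s)|_v$ if $s\in\mathbf D_v$, and $\lambda_v=0$
otherwise. We take all the radii to be at most $1$, so that $\lambda_v\ge0$. The
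$\lambda_v$ are local heights for the ample divisor $(s_0)$, so
\begin{equation}
\label{local}
\int\lambda_v\ge H/c-c.
\end{equation}

Let $K\supset k(s)$ be a field of definition of $\phi$ with $[K:\Q]\le cD$
\cite{Silverberg}. For $\ell$ and $\mathfrak l$ as in Section \ref{cm}, let
$V=\A[\mathfrak l]$, and let $Y\to S$ be the finite \'etale cover whose fibre at
$x$ is $\End_{\F_\ell}(V_x)$. The basis $e_1,\dots,e_d$ identifies $Y_{s_0}$
with $\Mat_d(\F_\ell)$. The endomorphism $\phi$ gives a point $y\in Y(K)$ above
$s$. By condition (a) and strong approximation \cite{MVW,Nori}, the geometric
monodromy group of $V$ contains $\G=\SL_d(\F_\ell)$ when $\ell$ is large.

We call $\ell$ {\sl admissible} if it is small, exceeds a suitable constant,
splits completely in $k$, and does not divide the discriminant of the minimal
polynomial of $\phi$ over $\Q$. This discriminant is a nonzero integer of
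absolute value at most $e^{cQ}$. So there are admissible primes larger than any
given small number. For admissible $\ell$, the eigenvalues of $y$ have
multiplicity at most $d-2$. Hence {\sl all points of the geometric component of
$Y$ through $y$ are nondegenerate matrices}.

\begin{lem}
\label{model}
Let $\ell$ be admissible. There are a rational function $w$ on $Y$, defined over
$k$, and a small polynomial $\Phi\in k[U,W]$, separable in $W$, such that:
\begin{enumerate}
\item[(i)] $(u,w)$ maps $Y$ birationally onto the curve $\Phi=0$;
\item[(ii)] $w$ is regular on $Y_{s_0}$ and at $y$, and
$\hgt(w(y))\le\ell^c(H+1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a projective embedding of $\A$ and an integer $u_1$ above which $u$ is
unramified. The comparison of naive and canonical heights in a family
\cite{MZ,Silverman} gives
\begin{equation}
\label{tors}
\hgt(P)\le c\,(\hgt(u(x))+1)
\end{equation}
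for all $x\in S(\Qb)$ and all torsion points $P\in\A_x$. Letting the height of
$x$ tend to infinity, we see that the curve $V\subset\A$ has degree at most
$\ell^c$.

Choose a ratio $\nu$ of two linear forms that is regular on the fibres of $V$
above $s_0$, $s$ and $u^{-1}(u_1)$, and injective on the union of the fibres
above $u^{-1}(u_1)$. Put
$$w(g)=\prod_{P\in V_x}\bigl(\alpha-\nu(P)-\beta\,\nu(gP)\bigr),
\qquad g\in Y_x.$$
For distinct points $g$ above $u_1$ these products are distinct polynomials in
$\alpha,\beta$. Choose integers $\alpha,\beta$ for which their values are
distinct. At each choice we only have to avoid a hypersurface of degree at most
$\ell^c$. So we can take $\alpha$, $\beta$ and the coefficients of $\nu$ to be
integers of absolute value at most $\ell^c$. Let $\Phi$ be the characteristic
polynomial of $w$ over $k(u)$, multiplied by the least common denominator of its
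coefficients. Then (i) holds, and (ii) follows from (\ref{tors}).

Let $r\in k(U)$ be a coefficient of the characteristic polynomial. By
(\ref{tors}) we have $\hgt(r(j))\le\ell^c(\hgt(j)+1)$ for all $j\in\Z$, with at
most $\ell^c$ exceptions. Letting $j\to\infty$ gives $\deg r\le\ell^c$.
Interpolation at $2\deg r+1$ integers of size at most $\ell^c$ then bounds the
height of the coefficients of $r$ by $\ell^c$. So $\Phi$ is small.
\end{proof}

For $z\in Y_{s_0}$ let $w_z(U)$ be the Taylor series of $w$ at $z$ in the local
parameter $u$. It is a root of $\Phi$, with coefficients in the field
$k(A_0[\ell])$, which has small degree. Choose $(B_v)$ as in (F2), depending only
on $v|_k$, and such that the disc $|u|_v<1/B_v$ lies in $\mathbf D_v$. The series
$w_z$ define analytic sections of $Y\to S$ over this disc. Since the cover is
\'etale, they are disjoint and fill up the fibres. So whenever
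$\lambda_v>\log B_v$, the point $y$ lies on the section through a unique
$z_v\in Y_{s_0}$, and
\begin{equation}
\label{sheet}
w(y)=w_{z_v}(u(s))\quad\text{$v$-adically.}
\end{equation}

\section{The height bound}
\label{height}

We now prove (\ref{goal}). Let $\Omega_0$ be the set of places $v$ that are
infinite or for which all elements of $G_v$ are neutral. For every embedding
$K\to\Qb$ that is induced by a non-neutral element of $\Gal(\Q)$, consider the
set of finite places $v$ such that the embedding is induced by an element of
$G_v$. Together with $\Omega_0$, these are at most $cD$ sets, and they cover
$\Omega$. By (\ref{local}) one of them, say $\Omega_*$, satisfies
\begin{equation}
\label{mass}
\int_{\Omega_*}\lambda_v\ge\frac{H}{c_0D}-c,
\end{equation}
where $c_0$ is a fixed positive integer. If $\Omega_*=\Omega_0$, put $\tau=1$.
Otherwise let $\tau\in\Gal(\Q)$ be a (non-neutral) element that induces the
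embedding in question. Neither $\Omega_*$ nor $\tau$ depends on $\ell$.

We denote the $\tau$-conjugates of our objects by $S'$, $s'$, $s'_0$, $u'$, $V'$,
$Y'$, $y'$, $w'$, $\Phi'$. The basis $\tau e_1,\dots,\tau e_d$ identifies
$Y'_{s'_0}$ with $\Mat_d(\F_\ell)$. Put
$$\y=(u(s),u'(s'),w(y),w'(y')).$$

\begin{lem}
\label{sigma}
Let $\ell$ be admissible. There is a subset
$\Sigma\subset Y_{s_0}\times Y'_{s'_0}$ with the following properties.
\begin{enumerate}
\item[(i)] If $v\in\Omega_*$ and $\lambda_v>\log B_v$ then
$|u'(s')|_v=|u(s)|_v$. Moreover $(y,y')$ lies on the sections through a pair
$(z_v,z'_v)\in\Sigma$, so that $w(y)=w_{z_v}(u(s))$ and
$w'(y')=w'_{z'_v}(u'(s'))$.
\item[(ii)] Let $z\in Y_{s_0}$ be nondegenerate and $z'\in Y'_{s'_0}$. Then the
proportion of elements of $\Sigma$ in the $\Delta$-orbit of $(z,z')$ is at most
$cD/\ell$ in each of the following cases:
\begin{enumerate}
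\item[(A)] $\Delta=\G\times\G$;
\item[(B)] $\Delta\subset\G\times\G$ maps onto both factors and is normalized by
the image of $\Gal(k_1)$, where $k_1\supset k$ and $2[k_1:\Q]<\ell-1$.
\end{enumerate}
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $\Omega_*=\Omega_0$, so that $y'=y$. Call a finite place $v\nmid\ell$
good if it does not lie above a fixed finite set of primes, outside which $S$
and $\A$ have good reduction and $\mathbf D_v$ is the residue disc. Let
$v\in\Omega_0$ be good, with $\lambda_v>\log B_v$. Then $\A_s$ and $A_0$ have the
same reduction. The cover $Y\to S$ extends to a finite \'etale cover at $v$, so
$y$ and $z_v$ also have the same reduction. Thus $z_v$ is the matrix of the
reduction of $\phi$, and it has a zero off-diagonal entry by Lemma
\ref{cmlemma}(i).

The other places lie above at most $cD$ places of $K$. If $\gamma\in\Gal(K)$
then $z_{\gamma v}=\rho(\gamma)z_v\rho(\gamma)^{-1}$, which has the same diagonal
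as $z_v$. So at these places the $(1,1)$-entry of $z_v$ lies in a set $N$ with
$\#N\le cD$. Let $\Sigma$ consist of the pairs $(z,z')$ such that $z$ has a zero
off-diagonal entry or has its $(1,1)$-entry in $N$. Then (i) holds, and (ii)
follows from Lemma \ref{sparse}(i).

Now suppose that $\tau$ is not neutral. Let $\Sigma$ be the set of pairs of
matrices that are conjugate by a diagonal matrix. For $v\in\Omega_*$ choose
$\sigma=\tau\gamma\in G_v$ with $\gamma\in\Gal(K)$. It is a $v$-adic isometry
that takes $y$ to $y'$. Applying it to the section through $z_v$ and to
(\ref{sheet}), we get (i) with $z'_v=\sigma z_v$. Indeed, the matrix of
$\sigma z_v$ is $\rho(\gamma)z_v\rho(\gamma)^{-1}$. Case (A) follows from Lemma
\ref{sparse}(i). An element $\gamma\in\Gal(k_1)$ acts on $V_0\times V'_0$ by the
pair of diagonal matrices $(\rho(\gamma),\rho(\tau^{-1}\gamma\tau))$. So case (B)
follows from Lemmas \ref{cmlemma}(ii) and \ref{sparse}(ii).
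\end{proof}

For an admissible $\ell$ we shall choose a small positive integer $a$ with
\begin{equation}
\label{aT}
\deg_W(\Phi)\,\hgt(w(y))\le a(H+1),\qquad\text{and put}\qquad T=5c_0Da.
\end{equation}
Such an $a$ exists by Lemma \ref{model}(ii).

\begin{lem}
\label{liouville}
Let $P(U,U',W,W')$ be a small polynomial of degree at most $a$ in each of $U,U'$
and at most $\deg_W(\Phi)$ in each of $W,W'$. Suppose that there is a small
family $(C_v)$ such that
\begin{equation}
\label{schwarz}
|P(\y)|_v\le C_v|u(s)|_v^T\quad\text{whenever $v\in\Omega_*$ and
$\lambda_v>\log C_v$.}
\end{equation}
Then either $P(\y)=0$ or $H$ is small.
\end{lem}

\begin{proof}
Assume that $P(\y)\ne0$ and apply the product formula. We use (\ref{schwarz})
where it is available and the trivial estimate elsewhere. The places of
$\Omega_*$ with $\lambda_v\le\log C_v$ contribute a small amount to
(\ref{mass}). By (\ref{aT}) and (\ref{mass}) we get
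$$0=\int\log|P(\y)|_v\le4aH-T\int_{\Omega_*}\lambda_v+Q^c\le-aH+Q^c.
\qedhere$$
\end{proof}

\begin{prop}
\label{curve}
Either $H$ is small, or there is a small polynomial $Z(U,U')$, irreducible over
$\Qb$, such that $Z(u(s),u'(s'))=0$.
\end{prop}

\begin{proof}
Choose an admissible $\ell$ that exceeds a sufficiently large multiple of $D^3$.
Let $Y_1$ and $Y_1'$ be the geometric components of $Y$ and $Y'$ through $y$ and
$y'$. Let $\Phi_1$ and $\Phi'_1$ be the corresponding irreducible factors of
$\Phi$ and $\Phi'$. They have the same degree $m$ in the second variable. The
fibre of $Y_1\times Y'_1$ above $(s_0,s'_0)$ has at most $m^2$ points and is
stable under $\G\times\G$. By Lemma \ref{sigma}(ii)(A), at most $cDm^2/\ell$ of
these points lie in $\Sigma$.

We look for a nonzero $P$, of degree less than $a$ in each of $U,U'$ and less
than $m$ in each of $W,W'$, such that for each of these points $(z,z')\in\Sigma$
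the series
$$P(U,U',w_z(U),w'_{z'}(U'))$$
vanishes to order at least $T$ at the origin. There are $a^2m^2$ unknowns and at
most $cDm^2T^2/\ell<a^2m^2$ linear equations. By (F2) and Cauchy's inequalities,
the matrix of this system has small height. Its entries lie in a field of small
degree. So Cramer's rule gives a small solution $P$. Lemma \ref{sigma}(i) and
the Schwarz lemma on the bidisc of radius $1/B_v$ give (\ref{schwarz}).

By Lemma \ref{liouville} we may assume that $P(\y)=0$. The monomials $w^iw'^j$
with $i,j<m$ form a basis of the function field of $Y_1\times Y'_1$ over
$\Qb(u,u')$. So $P$ is a nonzero function on this irreducible surface.
Eliminating $W$ and $W'$ from $P,\Phi_1,\Phi'_1$ by resultants, we obtain a small
nonzero polynomial in $U,U'$ that vanishes at $(u(s),u'(s'))$. We take for $Z$
one of its irreducible factors that vanishes there.
\end{proof}

\noindent{\bf End of the proof of (\ref{goal}).}
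Let $Z$ be as in Proposition \ref{curve}, of degree $\delta$. If $Z$ involves
only one variable then $H=\hgt(u(s))=\hgt(u'(s'))$ is small. So assume that it
involves both.

A Puiseux root $U'=\psi(U)$ of $Z$ of positive order defines a branch, through
$(s_0,s'_0)$, of an irreducible curve in $S\times S'$. Let $Z_\psi$ be the
normalization of this curve and $\beta_\psi\in Z_\psi$ the center of the branch.
The curve is a component of the inverse image of $Z=0$ under $u\times u'$, a map
of fixed degree. So the projections of $Z_\psi$ to $S$ and $S'$ are finite of
small degree, and $(Z_\psi,\beta_\psi)$ is defined over a field $k_\psi\supset k$
of small degree.

{\sl We now choose a new admissible prime $\ell$.} We take it larger than the
degrees of all these projections, larger than all the numbers
$2[k_\psi:\Q]+1$, and larger than a sufficiently large multiple of $D^2\delta$.
From here on $Y,w,\Phi,\y,\Sigma,a,T$ refer to the new prime, and we take
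$a\ge\delta$.

Consider the algebraic set
$$\Y:\quad Z(U,U')=\Phi(U,W)=\Phi'(U',W')=0.$$
It contains $\y$. View each of $Z,\Phi,\Phi'$ as a polynomial in its second
variable. If one of the leading coefficients or discriminants vanishes at $\y$
then $H$ is small. So we may assume that $\Y$ is \'etale over the $U$-line at
$\y$. Let $\Y_0$ be the unique irreducible component of $\Y$ through $\y$, and
$m$ its degree over the $U$-line. Then $\Y_0$ has exactly $m$ points with first
coordinate $U$ and values in the field of Puiseux series in $U$. Call such a
point {\sl marked} if it has the form
\begin{equation}
\label{arc}
\bigl(U,\ \psi(U),\ w_z(U),\ w'_{z'}(\psi(U))\bigr)
\end{equation}
with $\psi$ of positive order and $(z,z')\in\Sigma$.

{\sl There are at most $cDm/\ell$ marked points.} To see this, fix $\psi$ and
consider the set of all pairs $(z,z')$ for which (\ref{arc}) lies on $\Y_0$. For
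such a pair $z$ is nondegenerate, since it lies on the component of $Y$ through
$y$. The set is stable under the geometric monodromy group of $V\times V'$ on
$(Z_\psi,\beta_\psi)$. Let $\Delta$ be the commutator subgroup of that group. It
is normalized by the image of $\Gal(k_\psi)$. The group $\G$ is perfect, and it
has no proper subgroup of index less than $\ell$, because it is generated by
elements of order $\ell$. Since the projections of $Z_\psi$ have degree less than
$\ell$, it follows that $\Delta$ maps onto both factors of $\G\times\G$. Now we
apply Lemma \ref{sigma}(ii)(B) and sum over $\psi$.

Choose $m$ monomials $U'^iW^jW'^l$, with $i<\delta$ and $j,l<\deg_W(\Phi)$, that
form a basis of the function field of $\Y_0$ over $\Qb(U)$. We look for a nonzero
linear combination $P$ of them, whose coefficients are polynomials in $U$ of
degree less than $a$, that has order at least $T$ in $U$ at every marked point.
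Each $\psi$ has ramification index at most $\delta$. So there are $am$ unknowns
and at most $cDm\delta T/\ell<am$ equations.

Apply (F2) to $Z$, and to the polynomial whose roots are the inverses of the
roots of $Z$. By the Schwarz lemma we obtain a small family $(B^*_v)$, with
$B^*_v\ge B_v$, such that the following holds for $0<|U|_v<1/B^*_v$. All roots of
$Z$ converge; those of order $\le0$ have absolute value at least $1/B^*_v$; and
all the series (\ref{arc}) with $\psi$ of positive order converge and are bounded
by $B^*_v$. As before, it follows that our linear system has a small solution
$P\ne0$.

Let $v\in\Omega_*$ with $\lambda_v>\log B^*_v$, and fix a compatible system of
roots of $u(s)$. Then $u'(s')=\psi(u(s))$ for some root $\psi$ of $Z$. Since
$|u'(s')|_v=|u(s)|_v<1/B^*_v$, this root has positive order. By Lemma
\ref{sigma}(i), the $v$-adic arc (\ref{arc}) with $(z,z')=(z_v,z'_v)$ passes
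through $\y$. It lies on $\Y$ and hence on $\Y_0$, so it is marked. The Schwarz
lemma now gives (\ref{schwarz}).

By Lemma \ref{liouville} we may assume that $P(\y)=0$. But $P$ is not identically
zero on $\Y_0$. So $\y$ is an isolated common zero of $Z,\Phi,\Phi',P$, and $H$ is
small by (F1). This proves (\ref{goal}) and the first assertion of Theorem
\ref{general}. \qed

\section{Finiteness}
\label{finite}

We prove the second assertion of Theorem \ref{general}. Put $\iota=\iota_0$,
$a=a_\iota\ge2$ and $b=b_\iota\ge2$. Let $\Gr$ be the Grassmannian of
$a$-dimensional subspaces of $\C^d$.

\begin{lem}
\label{codim}
If $x\in\Mat_d(\C)$ is semisimple and not scalar, then the $x$-stable subspaces
form a subvariety of codimension at least $2$ in $\Gr$.
\end{lem}

\begin{proof}
Suppose that a stable subspace meets the $i$th eigenspace of $x$ in dimension
$a_i$ and codimension $b_i$. The component that contains it has codimension
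$$\sum_{i\ne j}a_ib_j\ge a_1(b-b_1)+(a-a_1)b_1.$$
The right-hand side is at least $b$ if $0<a_1<a$. Otherwise it is at least $a$,
because $0<a_1+b_1<d$.
\end{proof}

Cover the compact surface $S(\C)$ by finitely many closed coordinate discs. Over
such a disc $\mathbf B$ we trivialize $H_1(\A_s,\Z)$. The Hodge filtration of the
dual of $H_\iota$ gives a map $\Pi:\mathbf B\to\Gr$ that is holomorphic on a
neighbourhood of $\mathbf B$. By analytic continuation and condition (a),
\begin{equation}
\label{dense}
\text{$\Pi$ maps every infinite subset of $\mathbf B$ to a Zariski dense subset of
$\Gr$.}
\end{equation}

Let $\mathcal Z$ be the set of pairs $(x,s)$, where $s\in\mathbf B$ and $x$ is an
$F$-linear endomorphism of $H_1(\A_s,\R)$ whose action $x_\iota$ on the dual of
$H_\iota$ is semisimple, is not scalar, and preserves $\Pi(s)$. This set is
definable in the o-minimal structure $\R_{\rm an}$. Every exceptional
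$s\in\mathbf B$ occurs in a pair $(x,s)\in\mathcal Z$ with $x$ an integer matrix.
By (\ref{dense}) a given $x$ occurs with only finitely many $s$. So the set of
exceptional points is countable. Since it is stable under $\mathrm{Aut}(\C/k)$,
all its points are algebraic.

Let $s$ be an exceptional point of degree $D$ over $k$. By (\ref{goal}) and Lemma
\ref{norms} we have $\|\phi\|\le cD^c$. One of our discs $\mathbf B$ contains at
least $D/c$ conjugates of $s$. The metrics on $H_1(\A_s,\R)$ are comparable with
one another on $\mathbf B$. So these conjugates, with the conjugates of $\phi$,
give points of $\mathcal Z$ whose first coordinates are integer matrices with
entries at most $cD^c$ in absolute value.

We use the counting theorem of Habegger and Pila \cite[Corollary 7.2]{HP}. It
says that for every $\varepsilon>0$ there is a constant $c_\varepsilon$ with the
following property. Suppose that more than $c_\varepsilon N^\varepsilon$ points
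of $\mathbf B$ occur in $\mathcal Z$ with a rational $x$ of multiplicative height
at most $N$. Then $\mathcal Z$ contains a continuous path $(x(r),s(r))$,
$0\le r\le1$, with $x(r)$ semialgebraic and $s(r)$ non-constant.

If $D$ is large, we obtain such a path. The matrices $x(r)_\iota$ lie on a complex
algebraic set of dimension at most $1$. By Lemma \ref{codim}, the subspaces that
are stable under some semisimple non-scalar element of this set lie in a proper
subvariety of $\Gr$. This subvariety contains all the $\Pi(s(r))$, which
contradicts (\ref{dense}). So $D$ is bounded. Then the height of $s$ is bounded
too, and Northcott's theorem completes the proof of Theorem \ref{general}. \qed

\section{Cyclic covers and their jacobians}
\label{jac}

We prove Theorem \ref{main}. Rescaling $y$ and $t$, we may assume that $h$ is
monic. Put $F=\Q(\zeta_p)$. The dimension of $H_1(J_t,\Q)$ over $F$ is $d=n-1$ if
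$p\nmid n$, and $d=n-2$ otherwise. So $d\ge3$. For $1\le i\le p-1$ there are
$$n_i=\lceil ni/p\rceil-1$$
regular differentials of the form $x^jdx/y^i$, and the pairs $(a_\iota,b_\iota)$
are the pairs $(n_i,n_{p-i})$. Let $\iota_0$ correspond to $i=(p-1)/2$. Then
$b_{\iota_0}\ge a_{\iota_0}\ge1$. Moreover $a_{\iota_0}\ge2$ if and only if
$n(p-1)>4p$, that is, if and only if $(p,n)\notin\{(3,5),(3,6),(5,5)\}$.

\medskip
{\sl Monodromy.} Join a base point of the $t$-line to the $n-1$ critical values by
paths that meet only at the base point. Their lifts through the critical points
are $n-1$ arcs, which form a tree whose vertices are the roots of $h(x)-t$. The
half-twists along these arcs generate the braid group on $n$ strands. This group
acts irreducibly on $H_{\iota_0}$ and preserves a hermitian form of signature
$(a_{\iota_0},b_{\iota_0})$. The half-twists are conjugate, and act as complex
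reflections whose nontrivial eigenvalue is a primitive $2p$th root of unity
\cite[\S\S3--5]{McMullen}.

Carlson and Toledo \cite[\S7]{CaT} proved that a group generated by the complex
reflections, with a fixed root of unity $\ne\pm1$ as eigenvalue, in the vectors of
a single spanning orbit is either finite or Zariski dense in the projective
unitary group. Our group is not finite, because it is irreducible and the form is
indefinite. So its complex Zariski closure contains $\SL_d$, and the same is true
for its subgroups of finite index.

\medskip
{\sl The CM fibre.} The substitution $t=r^{-np}$ turns our curve into
$$y^p=r^{np}h(x/r^p)-1,$$
which is $y^p=x^n-1$ for $r=0$. So the family has potentially good reduction at
$t=\infty$. The same holds at the critical values, where the local monodromy is
finite. Hence $J_t$ extends to an abelian scheme $\A$ over a smooth projective
curve $S$ that is a finite cover of the $t$-line. Condition (a) of Theorem
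\ref{general} holds for $\A$.

The curve $y^p=x^n-1$ is a quotient of a Fermat curve, and $\mu_p\times\mu_n$ acts
on its first homology with distinct characters. The image $E$ of
$\Q[\mu_p\times\mu_n]$ in the endomorphism algebra of its jacobian therefore
satisfies condition (b).

\medskip
{\sl Proof of} (i) {\sl and} (iii). By \cite[Theorem 3.6]{Zarhin}, if
$\Q(\zeta_p)$ is a maximal commutative subalgebra of $\End(J_t)\otimes\Q$ then
$\End(J_t)=\Z[\zeta_p]$. So the points of $S$ above an exceptional $t$ are
exceptional, and both assertions follow from Theorem \ref{general}.

\medskip
{\sl Proof of} (ii). In the three remaining cases $a_{\iota_0}=1$, and
$a_\iota b_\iota=0$ for every $\iota$ other than $\iota_0$ and its conjugate. Let
$\omega_t=dx/y^{(p-1)/2}$. Suppose that $\int_\gamma\omega_t=0$ for some nonzero
$\gamma\in H_1(J_t,\Q)$. Then each eigencomponent of $\gamma$ is of pure Hodge
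type. So $F\gamma$ is a Hodge substructure, $J_t$ is not simple, and $t$ is
exceptional.

Take any non-critical $t_1$. The period map is not constant, so there is
$\gamma_1\in H_1(J_{t_1},\R)$ such that the holomorphic function
$t\mapsto\int_{\gamma_1}\omega_t$ has an isolated zero at $t_1$. By Rouch\'e's
theorem, for every rational $\gamma$ close to $\gamma_1$ the function
$\int_\gamma\omega_t$ has a zero close to $t_1$. So the exceptional $t$ are dense.
\qed

\begin{thebibliography}{99}

\bibitem{Andre} Y. Andr\'e, {\em $G$-functions and geometry} (Vieweg, 1989).

\bibitem{BB} Yu. Bilu and A. Borichev, Remarks on Eisenstein's theorem.
{\em J. Aust. Math. Soc.} {\bf 94} (2013), 158--180; arXiv:1112.2290.

\bibitem{Bombieri} E. Bombieri, On Weil's ``th\'eor\`eme de d\'ecomposition''.
{\em Amer. J. Math.} {\bf 105} (1983), 295--308.

\bibitem{BG} E. Bombieri and W. Gubler, {\em Heights in Diophantine geometry}
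(Cambridge University Press, 2006).

\bibitem{CT} A. Cadoret and A. Tamagawa, A uniform open image theorem for
$\ell$-adic representations, II. {\em Duke Math. J.} {\bf 162} (2013),
2301--2344.

\bibitem{CaT} J. A. Carlson and D. Toledo, Discriminant complements and kernels of
monodromy representations. {\em Duke Math. J.} {\bf 97} (1999), 621--648.

\bibitem{Daw} C. Daw, Unlikely intersections in Shimura varieties and beyond: a
survey. arXiv:2506.02900.

\bibitem{DOP} C. Daw, M. Orr and G. Papas, Some new cases of Zilber--Pink in
$Y(1)^3$. arXiv:2510.09603.

\bibitem{Deligne} P. Deligne, Le lemme de Gabber. {\em Ast\'erisque} {\bf 127}
(1985), 131--150.

\bibitem{Griffiths} P. Griffiths, Periods of integrals on algebraic manifolds,
III. {\em Publ. Math. IH\'ES} {\bf 38} (1970), 125--180.

\bibitem{HP} P. Habegger and J. Pila, O-minimality and certain atypical
intersections. {\em Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 49} (2016), 813--858.

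\bibitem{Hartshorne} R. Hartshorne, Ample vector bundles on curves.
{\em Nagoya Math. J.} {\bf 43} (1971), 73--89.

\bibitem{KPS} T. Krick, L. M. Pardo and M. Sombra, Sharp estimates for the
arithmetic Nullstellensatz. {\em Duke Math. J.} {\bf 109} (2001), 521--598.

\bibitem{MZ} Yu. I. Manin and Yu. G. Zarhin, Height on families of abelian
varieties. {\em Math. USSR Sb.} {\bf 18} (1972), 169--179.

\bibitem{MW} D. Masser and G. W\"ustholz, Endomorphism estimates for abelian
varieties. {\em Math. Z.} {\bf 215} (1994), 641--653.

\bibitem{MVW} C. R. Matthews, L. N. Vaserstein and B. Weisfeiler, Congruence
properties of Zariski-dense subgroups I. {\em Proc. London Math. Soc.} (3)
{\bf 48} (1984), 514--532.

\bibitem{McMullen} C. T. McMullen, Braid groups and Hodge theory.
{\em Math. Ann.} {\bf 355} (2013), 893--946.

\bibitem{Nori} M. V. Nori, On subgroups of $\GL_n(\F_p)$. {\em Invent. Math.}
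{\bf 88} (1987), 257--275.

\bibitem{OpenAI} OpenAI, Elliptic squares and Zilber--Pink for curves in
$\mathcal A_2$; The $E\times\mathrm{CM}$ component of Zilber--Pink for curves in
$\mathcal A_2$. Preprints (2026), github.com/openai/math.

\bibitem{PapasG} G. Papas, On the $v$-adic values of $G$-functions.
arXiv:2510.11806.

\bibitem{PapasY} G. Papas, The Zilber--Pink conjecture for curves in $Y(1)^3$.
arXiv:2611.39180.

\bibitem{PZ} J. Pila and U. Zannier, Rational points in periodic analytic sets and
the Manin--Mumford conjecture. {\em Rend. Lincei Mat. Appl.} {\bf 19} (2008),
149--162.

\bibitem{Silverberg} A. Silverberg, Fields of definition for homomorphisms of
abelian varieties. {\em J. Pure Appl. Algebra} {\bf 77} (1992), 253--262.

\bibitem{Silverman} J. H. Silverman, Heights and the specialization map for
families of abelian varieties. {\em J. reine angew. Math.} {\bf 342} (1983),
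197--211.

\bibitem{Tate} J. Tate, Classes d'isog\'enie des vari\'et\'es ab\'eliennes sur un
corps fini. {\em S\'eminaire Bourbaki} 1968/69, expos\'e 352.

\bibitem{Zarhin} Yu. G. Zarhin, The endomorphism rings of jacobians of cyclic
covers of the projective line. {\em Math. Proc. Cambridge Philos. Soc.}
{\bf 136} (2004), 257--267.

\end{thebibliography}
\end{document}
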